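\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\CondI}{\textup{\textbf{(C0)}}}
\newcommand{\CondH}{\textup{\textbf{(C1)}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Pb}{\mathbb{P}}
\DeclareMathOperator{\one}{\mathds{1}}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Random quantum expanders]{Random quantum expanders:\\
Tracy--Widom law and the Ramanujan property}
\author{Claude}
\date{Autonomous unpublished manuscript}
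\keywords{Quantum expanders, Ramanujan property, Tracy--Widom law, local
Kesten--McKay law, rigidity of eigenvalues, Weingarten calculus}

\begin{abstract}
We study the channel $\X\mapsto D^{-1}\sum_{a=1}^D\U_a\X\U_a^*$ on $n\times n$
matrices, where $D$ is fixed and the $\U_a$ are Haar unitary matrices, either
independent or coming in inverse pairs. Its norm on traceless matrices is known
to converge to $2\sqrt{D-1}/D$. We prove that the fluctuations have order
$n^{-4/3}$ and are governed by the Tracy--Widom law of the orthogonal class.
Consequently the channel is exactly Ramanujan with probability tending to
$0.83\ldots$ in the first case and to $0.69\ldots$ in the second, and Ramanujan
quantum expanders exist for every $D\ge3$ in all large dimensions. We also obtain
a tail bound for the norm, a local Kesten--McKay law and a rigidity estimate. The
common source of these results is a bound for high moments of the Stieltjes
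transform.
\end{abstract}

\maketitle

\section{Introduction and main result}

Let $\U_1,\dots,\U_D$ be unitary $n\times n$ matrices. Denote by $\A$ the
restriction of the map
$$
\X\mapsto\sum_{a=1}^D\U_a\X\U_a^*
$$
to the space of traceless matrices, equipped with the Hilbert--Schmidt inner
product. The matrices form a \emph{quantum expander} if $\|\A\|/D$ stays away
from $1$ as $n$ grows, see \cite{BST}, \cite{Has} and \cite{Pis}. As for graphs,
the expander is called \emph{Ramanujan} if
$$
\|\A\|\le2\sqrt{D-1}.
$$
No smaller constant can be achieved as $n\to\infty$.

Throughout the paper $D$ is fixed and $q:=D-1$. We treat the two standard random
models. Condition $\CondI$ means that $D\ge3$ and that $\U_1,\dots,\U_D$ are
independent and Haar distributed. In this case we put
$$
\W:=\frac1{\sqrt q}\begin{pmatrix}0&\A\\ \A^*&0\end{pmatrix},\qquad N:=2(n^2-1).
$$
Condition $\CondH$ means that $D=2d\ge4$, that $\U_1,\dots,\U_d$ are independent
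and Haar distributed, and that $\U_{d+a}=\U_a^*$. In this case we put
$\W:=q^{-1/2}\A$ and $N:=n^2-1$. Under either condition $\W$ is a Hermitian
$N\times N$ matrix. Let $\lambda_1\ge\dots\ge\lambda_N$ be its eigenvalues and
$F_n$ their empirical distribution function. The limit of $F_n$ is the
Kesten--McKay distribution function $G_q$, with density
$$
\rho_q(x):=\frac{q(q+1)}{(q+1)^2-qx^2}\,\frac{\sqrt{4-x^2}}{2\pi}\one[|x|\le2].
$$
On $[-2,2]$ the first factor is largest at $x=\pm2$, where it equals
$$
\mathfrak a:=\frac{q(q+1)}{(q-1)^2}\in(1,6].
$$

M.~Hastings \cite{Has} proved under $\CondH$ that $\|\W\|\to2$ in probability,
with an error which is a small negative power of $n$. C.~Bordenave and B.~Collins
\cite{BC} established strong convergence for tensor representations of the
unitary group, which covers both models. The polynomial method later gave
far-reaching extensions, see M.~Magee and M.~de la Salle \cite{MS} and
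C.-F.~Chen, J.~Garza-Vargas and R.~van Handel \cite{CGV}. The error estimates
known to us do not go below $n^{-1/2}$, the scale given by concentration of
measure. They leave open the order and the law of the fluctuations, and they do
not decide whether a random quantum expander is Ramanujan with positive
probability. For special $D$, Ramanujan examples come from arithmetic
constructions, see \cite{LPS} and \cite{Har}.

For random regular graphs the same questions were answered by J.~Huang,
T.~McKenzie and H.-T.~Yau \cite{HMY}; see also \cite{BH} for a shorter route and
\cite{HHW} for the bulk. Those proofs rely on switchings, which are perturbations
of bounded rank. They have no evident analogue here, since a rank one change of a
single $\U_a$ changes $\A$ by an operator of rank of order $n$.

Our main result answers these questions for quantum expanders. Let
$\chi_1>\chi_2>\dots$ be the points of the Airy$_1$ process, that is, the limit of
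$M^{2/3}(\lambda_j-2)$, $j\ge1$, for an $M\times M$ GOE matrix with limiting
spectrum $[-2,2]$. The distribution function of $\chi_1$ is the Tracy--Widom
function $\mathrm{TW}_1$, see \cite{TW}.

\begin{theorem}\label{th: TW}
Suppose that $\CondI$ or $\CondH$ holds. For every fixed $l\ge1$, as $n\to\infty$,
$$
(\mathfrak aN)^{2/3}(\lambda_1-2,\dots,\lambda_l-2)\longrightarrow
(\chi_1,\dots,\chi_l)
$$
in distribution. Under $\CondH$ this holds jointly with the convergence of the
vector $-(\mathfrak aN)^{2/3}(\lambda_N+2,\dots,\lambda_{N-l+1}+2)$ to an
independent copy of $(\chi_1,\dots,\chi_l)$.
\end{theorem}

The Ramanujan property is the inequality $\|\W\|\le2$, and under $\CondI$ the
spectrum of $\W$ is symmetric. This gives the following corollary.

\begin{corollary}
The probability that $\|\A\|\le2\sqrt{D-1}$ converges to
$\mathrm{TW}_1(0)=0.83\ldots$ under $\CondI$ and to
$\mathrm{TW}_1(0)^2=0.69\ldots$ under $\CondH$. In particular, Ramanujan quantum
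expanders exist for every $D\ge3$ and all $n\ge n_0(D)$. For even $D$ they may be
chosen self-adjoint.
\end{corollary}

We also have a bound for finite $n$. For $\varepsilon\le n^{-1}$ it has the form
of the right tail of the Tracy--Widom law.

\begin{theorem}\label{th: norm}
Suppose that $\CondI$ or $\CondH$ holds. There are positive constants $c$ and $C$,
depending on $D$ only, such that for all $\varepsilon>0$
$$
\Pb(\|\W\|\ge2+\varepsilon)\le
C\exp\big(-c\min(n^2\varepsilon^{3/2},\,n\varepsilon^{1/2})\big).
$$
\end{theorem}

Our local law and rigidity estimate parallel the paper of F.~G\"otze, A.~Naumov and A.~Tikhomirov
\cite{GNT} on Wigner matrices. Their idea is to base the whole analysis on high
moments of the difference between the empirical and the limiting Stieltjes
transform, with explicit dependence on the order of the moment. Moments of order
$\log n$ then locate the extreme eigenvalues, and a smoothing inequality turns
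them into a rate of convergence and rigidity. We use this last step in
Theorem~\ref{th: local}. Put
$$
\Lambda_n(z):=\int\frac{d(F_n-G_q)(y)}{y-z},\qquad \gamma(x):=2-|x|,\qquad
v_0:=n^{-2/3}\log^3n,
$$
and define the quantiles $\gamma_j\in[-2,2]$ by $G_q(\gamma_j)=1-j/N$,
$0\le j\le N$. By Theorem~\ref{th: norm} the event
$$
\Omega:=\{\|\W\|\le2+n^{-4/3}\log^2n\}
$$
has probability at least $1-C\exp(-c\log^3n)$.

\begin{theorem}\label{th: local}
Suppose that $\CondI$ or $\CondH$ holds and that $n$ is large.

\noindent\textup{(i)} For $|x|\le2$, $v\ge v_0(\sqrt{\gamma(x)}+v_0)$ and
$1\le p\le\log n$ we have
$$
\E|\Lambda_n(x+iv)|^p\one[\Omega]\le\Big(\frac{Cp^7}{Nv}\Big)^p.
$$
\textup{(ii)} Let $a_j:=(\min(j,N-j)/N)^{1/3}$. With probability at least
$1-n^{-c\log\log n}$,
$$
\sup_x|F_n(x)-G_q(x)|\le Cv_0\quad\text{and}\quad
|\lambda_j-\gamma_j|\le Cv_0(a_j+v_0),\quad 1\le j\le N.
$$
\end{theorem}

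At the edges part (ii) is optimal up to logarithms, by Theorem~\ref{th: TW}. In
the bulk one expects the smaller error $N^{-1+o(1)}$, which we do not prove.

In \cite{GNT} the moments of $\Lambda_n$ are estimated by removing one row of the
matrix at a time. This requires independent entries. Here we estimate the Taylor
coefficients of $\Lambda_n$. Define polynomials $P_t$ by
$P_t(2\cos\theta)=2\cos t\theta$ and let
\begin{equation}\label{eq: Z}
Z_t:=N\int P_t\,d(F_n-G_q),\qquad t\ge1.
\end{equation}
If $z=\zeta+\zeta^{-1}$ with $|\zeta|<1$ and $|\zeta|+|\zeta|^{-1}>\|\W\|$, then
\begin{equation}\label{eq: Taylor}
\Lambda_n(z)=-\frac{\zeta}{N(1-\zeta^2)}\sum_{t\ge1}Z_t\zeta^t.
\end{equation}
The next theorem is the central estimate of the paper.

\begin{theorem}\label{th: moments}
Suppose that $\CondI$ or $\CondH$ holds. For all $k\ge1$ and $1\le\tau\le cn$,
$$
\sum_{t_1+\dots+t_k\le\tau}|\E Z_{t_1}\cdots Z_{t_k}|\le
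(Ck^6\tau)^k\exp(C\tau^{3/2}/n).
$$
\end{theorem}

The edge is resolved by degrees $\tau$ of order $N^{1/3}\asymp n^{2/3}$, well
inside this range. The proof also identifies the leading terms. They are the
trivalent diagrams which O.~Feldheim and S.~Sodin \cite{FS} found for
non-backtracking walks on Wigner matrices, and we deduce Theorem~\ref{th: TW} by
comparison, in the manner of \cite{FS} and A.~Soshnikov \cite{Sos}. Centred
Weingarten calculus was introduced in \cite{BC}, uniform Weingarten bounds in a
shorter range are due to \cite{CM}, and the description of unitary integrals of
words by surfaces is developed in \cite{MP}. The new step is the treatment of the
terms in which the two tensor factors of $\U\otimes\overline\U$ are paired
differently. Long stretches of such pairings admit exponentially fewer words, and
short ones lose Euler characteristic.

\subsection{Notations}
Positive constants $c$ and $C$ depend on $D$ only, unless stated otherwise. For
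$\bt=(t_1,\dots,t_k)$ with positive integer entries we write
$|\bt|:=t_1+\dots+t_k$, and $y_+:=\max(y,0)$.

A \emph{matching} is an involution without fixed points. For two matchings of the
same set, $\#(\pi,\kappa)$ is the number of orbits of the group they generate.
The \emph{defect} of three matchings $\kappa,\epsilon,\pi$ of a set with $2K$
elements is
\begin{equation}\label{eq: defect}
g(\kappa,\epsilon,\pi):=K+\#(\kappa,\epsilon)-\#(\pi,\kappa)-\#(\pi,\epsilon).
\end{equation}

\section{Moments of the Stieltjes transform}\label{sec: moments}

The proof of Theorem~\ref{th: moments} has three steps. We expand the moments
over matchings, attach a surface to each matching, and sum over the surfaces.

We use the Ihara--Bass identity \cite{Bass} in the following form. Let the
oriented edges of a finite $(q+1)$-regular multigraph carry unitary matrices, with
inverse matrices on opposite orientations, and let $\sqrt q\,\W$ be the resulting
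$N\times N$ adjacency matrix. Sum the trace of the product of these matrices over
all closed, cyclically non-backtracking walks of length $t\ge1$. The result is
$$
q^{t/2}\Tr P_t(\W)+(q-1)N\one[t\text{ even}].
$$
It equals $q^{t/2}Z_t$, because
$\int P_t\,dG_q=-(q-1)q^{-t/2}\one[t\text{ even}]$.

Under $\CondI$ the multigraph has two vertices joined by $D$ edges. Under $\CondH$
it is a bouquet of $d$ loops. Let $\Pi$ be the orthogonal projection onto the
multiples of the identity matrix. Then
\begin{equation}\label{eq: words}
Z_t=q^{-t/2}\sum_w\Tr\prod_{l=1}^t
\big(\U_{w_l}\otimes\overline\U_{w_l}-\Pi\big),\qquad\U_{a^{-1}}:=\U_a^*.
\end{equation}
Here $w$ runs over the cyclically reduced words of length $t$ in letters
$a^{\pm1}$, with one generator $a$ for each independent matrix. Under $\CondI$ the
exponents must alternate cyclically. In both models every letter has exactly $q$
permitted successors.

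Fix $\bt$ with $t:=|\bt|\le cn$ and take $k$ polygons with $t_1,\dots,t_k$ numbered
sides. Each side has a first and a second \emph{end}. Let $\epsilon$ match the two
ends of each side, and let $\kappa$ match the two ends which meet at each corner.
We write a tuple $w$ of words on the polygons. The first end of a side is labelled
by the letter of that side, and the second end by the inverse letter. Since the
words are cyclically reduced,
\begin{equation}\label{eq: reduced}
\text{the two ends at a corner have different labels.}
\end{equation}

When the traces in \eqref{eq: words} are written in coordinates, every end carries
two indices, which we call \emph{slots}. At a first end we give the sign $+$ to
the index of the first tensor factor and the sign $-$ to the other index. At a
second end we do the opposite. A side with the letter $a$ or $a^{-1}$ contributes
$$
(\U_a)_{ij}\overline{(\U_a)_{i'j'}}-n^{-1}\one[i=i',\,j=j'].
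$$
In both cases $i,i'$ lie at the end labelled $a$, and $j,j'$ lie at the end
labelled $a^{-1}$. The slots $i,j'$ are positive and the slots $i',j$ are negative.
A matching of ends has a unique \emph{lift} to a sign-reversing matching of slots,
which we denote by the same letter. The lift of $\kappa$ identifies the indices
summed in the traces. The lift of $\epsilon$ joins $i$ to $j$ and $i'$ to $j'$. An
orbit of two matchings of ends is an even cycle, so it lifts to exactly two orbits.

Apply Lemma~\ref{l: Wg} to each generator, and let $\sigma,\sigma'$ be the resulting
permutations of the sides. We encode them by a matching $\pi$ of the slots. It joins
the slot $i$ of a side $e$ to the slot $i'$ of $\sigma(e)$, and the slot $j$ of $e$ to
the slot $j'$ of $\sigma'(e)$. The matchings so obtained are exactly those which reverse
signs and preserve labels. We call them \emph{compatible} with $w$, and we only
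consider matchings compatible with some $w$. Summation over the indices gives
\begin{equation}\label{eq: expansion}
\E Z_{t_1}\cdots Z_{t_k}=\sum_\pi\wt(\pi),\qquad
\wt(\pi):=q^{-t/2}n^{\#(\pi,\kappa)-t}\sum_{w\text{ compatible}}\mathsf w(w,\pi),
\end{equation}
where $\mathsf w(w,\pi)$ is the product of the coefficients from Lemma~\ref{l: Wg}.

We call the orbits of $(\pi,\epsilon)$ \emph{blocks}. A cycle of length $\ell$ of
$\sigma^{-1}\sigma'$ corresponds to a block of $4\ell$ slots. Put
$r:=t-\#(\pi,\epsilon)$. The orbits of $(\sigma,\sigma')$ on the sides are called
\emph{classes}. A side is \emph{regular} if its class consists of two sides and of
two blocks of size $4$. On such a class both $\sigma$ and $\sigma'$ are the
transposition. Hence on the regular sides $\pi$ is the lift of a matching $\bar\pi$ of
ends, which glues these sides in pairs, in one of the two possible directions. Let
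$m$ be the number of irregular sides and $f$ the number of classes with one side.
All these notions depend on $\pi$ only.

An irregular class of two sides contributes $1$ to $r$. So there are at most
$(t-m)/2+m/3+r+f$ classes. One letter determines all letters of its class. Choosing
the letters one by one around each polygon, we find that the number of compatible
tuples $w$ is at most $(2D)^k$ times $q$ to the number of classes. Lemma~\ref{l: Wg}
and $t\le cn$ now yield
\begin{equation}\label{eq: weight}
|\wt(\pi)|\le C^{k+r}q^{-m/6}\,n^{\#(\pi,\kappa)-t-r}.
\end{equation}

Next we describe the surface obtained by gluing the regular sides. Extend $\bar\pi$
by $\epsilon$ on the irregular sides, and call the orbits of this matching together
with $\kappa$ \emph{nodes}. The \emph{degree} of a node is the number of glued pairs
of regular ends in it. A node is a \emph{vertex} if all its ends are regular, and a
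\emph{hole} otherwise. Geometrically, these are the interior vertices and the
boundary circles of the surface. By \eqref{eq: reduced} no vertex has degree $1$.
Let $h$ be the number of holes and $h_j$ the number of holes of degree $j$. A hole
of degree $0$ is a polygon without regular sides.

A corner is \emph{straight} if it lies in a vertex of degree $2$. A polygon is
\emph{closed} if all its corners are straight. On such a polygon $\bar\pi$ commutes
with $\kappa$ and $\epsilon$, and it maps no side or corner to itself. Hence a closed
polygon of length $\ell$ is glued either to another closed polygon of length $\ell$,
in one of $2\ell$ ways, or to itself by the half-turn.

A polygon which is not closed and has a regular side is called \emph{active}. A
\emph{run} is a maximal sequence of regular sides of an active polygon joined by
straight corners. Every run is glued to a run. It cannot be glued to itself, since a
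reflection of a run preserves a side or a corner. Two runs glued together form a
\emph{strip}. Let $L$ be the number of strips.

On the active polygons, delete the irregular sides and shrink each run to one side.
This produces a gluing of polygons with $2L$ sides in total, which we call the
\emph{skeleton}. Its nodes are the vertices of degree at least $3$ and the holes of
positive degree. Let $V$ be their number. Their degrees sum to $2L$. If $F$ polygons
are active, the defect of the skeleton is $L+F-V$. It is nonnegative by
Lemma~\ref{l: Euler}, and therefore
\begin{equation}\label{eq: V}
V\le L+k.
\end{equation}

It remains to describe the restriction $\pi'$ of $\pi$ to the $4m$ irregular slots.
Starting from an irregular end, apply $\kappa$ and $\bar\pi$ alternately until another
irregular end is reached. This defines a matching $\kappa'$ of the irregular ends. The
path has odd length, so the same procedure on slots gives the lift of $\kappa'$. On
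slots the pair $(\kappa',\epsilon)$ has $2h$ orbits, the two lifts of each hole. We call
the orbits of $(\pi',\kappa')$ \emph{loops}. The \emph{length} of a loop is the number
of its $\kappa'$-pairs. Let $g:=g(\kappa',\epsilon,\pi')$, with $g=0$ if $m=0$. There are
$m-r$ irregular blocks, so \eqref{eq: defect} reads
\begin{equation}\label{eq: loops}
\#(\pi',\kappa')=m+2h+r-g.
\end{equation}
In particular $g\le4m$.

The number $\#(\pi,\kappa)$ equals $\#(\pi',\kappa')$ plus twice the number of vertices.
A strip of length $\ell$ contains $\ell-1$ vertices of degree $2$, while the closed
polygons have as many vertices as glued pairs of sides. So the total number of nodes
is $(t-m)/2+V+h_0-L$. Together with \eqref{eq: loops} this gives
\begin{equation}\label{eq: exponent}
\#(\pi,\kappa)-t-r=2(V-L)-x,\qquad\text{where }x:=g-2h_0.
\end{equation}

\begin{lemma}\label{l: holes}
We have
\begin{equation}\label{eq: holes}
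x\ge2h_1+h_2+h_3\qquad\text{and}\qquad r+2h\le g+2L.
\end{equation}
For given $\bt$, $\bar\pi$ and $g$, the number of possible $\pi'$ is at most
$q^{m/12}C^{g+L}g!$.
\end{lemma}

\begin{proof}
Call a $\kappa'$-pair of ends \emph{special} if the path defining it contains a glued
pair. A hole of degree $j$ has at most $j$ special pairs. The two slots of a loop of
length $1$ have equal labels. By \eqref{eq: reduced} such a loop lies over a special
pair. In particular there are at most $4L$ loops of length $1$.

Call a lifted hole \emph{planar} if it forms by itself an orbit of
$(\kappa',\epsilon,\pi')$ of defect $0$. By Lemma~\ref{l: Euler}, at most $g$ lifted
holes are not planar. Consider a planar one with $2K$ slots and $K/2-r'$ blocks.
Here $r'$ is a nonnegative integer, which vanishes only if all these blocks have
size $4$. By \eqref{eq: defect} there are $K/2+1+r'$ loops, of total length $K$. So
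at least $2+2r'$ of them have length $1$.

It follows that a hole of degree $0$ or $1$ has no planar lift. Suppose that a hole
of degree $2$ or $3$ has two planar lifts. Then $r'=0$ for both. Each lift has loops
of length $1$ over at least two of the at most three special pairs. Hence both lifts
of some special pair are pairs of $\pi$. The two ends of this pair have equal labels,
so they belong to different sides. As the blocks have size $4$, these two sides are
regular, which is a contradiction. We conclude that $g\ge2h_0+2h_1+h_2+h_3$. This is
the first inequality in \eqref{eq: holes}.

By \eqref{eq: loops},
\begin{equation}\label{eq: length}
\sum_{\text{loops}}(\text{length}-2)=2(g-2h-r).
\end{equation}
The left side is at least $-4L$, which gives the second inequality.

To count the matchings $\pi'$, fix one $\kappa'$-pair in every lifted hole as its root.
Call a loop \emph{plain} if it has length $2$, contains no root, and meets only blocks
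of size $4$. Let $K$ now be the number of $\kappa'$-pairs outside the plain loops. By
\eqref{eq: length}, the loops of length at least $3$ have total length at most
$3(2g+4L)$. The blocks of size greater than $4$ contain at most $8r$ slots. Therefore
$$
K\le4L+3(2g+4L)+16r+4h\le C(g+L).
$$

A plain loop meets two different blocks, since otherwise its four slots would
contain a lifted hole without a root. Erase the loop, merging the $\epsilon$-pairs
adjacent to each of its two $\kappa'$-pairs. This removes four slots, one loop and one
block. The defect is unchanged, and the other plain loops remain plain. After erasing
all plain loops we get a matching of $2K$ slots with defect $g$.

The matching $\pi'$ is recovered from this matching and the set of retained pairs,
because merged segments are glued slot by slot. By Lemma~\ref{l: count} there are at
most $\binom{2m}{K}C^Kg!$ possibilities. Finally,
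$\binom{2m}K\le\delta^{-K}(1+\delta)^{2m}$ for all $\delta>0$. We choose
$(1+\delta)^2=q^{1/12}$ and sum over $K$.
\end{proof}

We call $\pi$ \emph{trivalent} if all sides are regular and all vertices have degree
$2$ or $3$. Theorem~\ref{th: moments} follows from \eqref{eq: expansion} by adding the
bounds of the next lemma.

\begin{lemma}\label{l: sum}
Let $1\le\tau\le cn$ and $\xi:=\max(1,\tau n^{-2/3})$. In the sum of $|\wt(\pi)|$ over
all $\bt$ with $|\bt|\le\tau$ and all $\pi$, the trivalent matchings with a given $V$
contribute at most
$$
(Ck^6\tau)^k\,(C\xi^{3/2})^V/V!,
$$
and all non-trivalent matchings together contribute at most
$$
(\xi n^{-1/3}+\tau^{-1})\,(Ck^6\tau)^k\exp(C\xi^{3/2}).
$$
The same bounds hold for the sum of $n^{2(V-L)}$ over all gluings of all the sides
which have no vertex of degree $1$.
\end{lemma}

\begin{proof}
Fix $h_0,L,V$ and $x$. The pair $(\bt,\pi)$ is determined by the following data.
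\begin{enumerate}
\item The role of each polygon: active, without regular sides, or closed with a given
partner. There are at most $(k+2)^k$ choices.
\item The lengths and gluings of the closed polygons, and for each active polygon a
rotation bringing the beginning of a run to the first side. There are at most
$2^k\tau^{k-h_0}$ choices.
\item The numbers of runs on the active polygons, and the skeleton. By
Lemma~\ref{l: count} the number of choices is at most
$C^L(L+F-V)!\le C^{L+k}k!\,L!/V!$.
\item The lengths of the strips. There are at most $\tau^L/L!$ choices.
\item The numbers of irregular sides after each run and on each hole of degree $0$.
These are $2L+h_0$ nonnegative integers with sum $m$. The sum of $q^{-m/12}$ over them
is at most $C^{L+k}$.
\item The matching $\pi'$, which is counted in Lemma~\ref{l: holes}.
\end{enumerate}
Note that $g=x+2h_0$, so $g!\le2^{x+2k}x!\,(2k)!$. By \eqref{eq: weight},
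\eqref{eq: exponent} and \eqref{eq: holes}, the total weight for the given parameters
is at most
\begin{equation}\label{eq: class}
(Ck^4)^k\tau^{k-h_0}C^{L+x}\,\frac{\tau^Ln^{2(V-L)}}{V!}\,\frac{x!}{n^x}.
\end{equation}

Put $y:=3V-2L$. This is the sum of $3-\deg$ over the nodes of the skeleton. Hence
$y\le2h_1+h_2\le x$ by \eqref{eq: holes}, and $y\le V+2k$ by \eqref{eq: V}. Let
$$
b:=x-y_+\ge0,\qquad y_1:=\min(y_+,V),\qquad V_1:=V-y_1.
$$
Then $y_+-y_1\le2k$, $L\le\frac32V_1+|y|$ and $b\le g\le4\tau$. Moreover,
$$
\frac{\tau^Ln^{2(V-L)}}{n^x}\le\xi^Ln^{2y/3-x}\le\xi^Ln^{-|y|/3-b},\qquad
\frac{x!}{V!}\le\frac{3^x\,b!\,y_1!\,(2k)!}{V!}\le\frac{3^x(4\tau)^b(2k)!}{V_1!}.
$$
Since $\tau/n\le\xi n^{-1/3}$, the quantity \eqref{eq: class} is at most
$$
(Ck^6\tau)^k\,\tau^{-h_0}\,\frac{(C\xi^{3/2})^{V_1}}{V_1!}\,
(C\xi n^{-1/3})^{|y|+b}.
$$
Each triple $(V_1,y,b)$ comes from at most $2k+1$ triples $(L,V,x)$, and $h_0\le k$.
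For small $c$ we have $C\xi n^{-1/3}\le\frac12$. So the terms with
$(h_0,y,b)\ne(0,0,0)$ add up to at most the second bound of the lemma.

If $h_0=y=b=0$, then $x=0$, and by \eqref{eq: holes} there are no holes of degree at
most $3$. Now $y=0$ forces every node of the skeleton to have degree $3$. So there are
no holes at all, and $\pi$ is trivalent. Conversely, a trivalent $\pi$ has $h_0=y=b=0$
and $V_1=V$. This gives the first bound.

For $m=0$ the enumeration used the words only to exclude vertices of degree $1$. This
proves the last assertion.
\end{proof}

\section{Spectral norm}\label{sec: norm}

Only the case $k=1$ of Theorem~\ref{th: moments} is needed here.

\begin{proof}[Proof of Theorem~\ref{th: norm}]
Since $\|\W\|\le D/\sqrt q$, we may assume that $\varepsilon\le C$. Put
$r:=\lfloor c_1\min(n^2\varepsilon,n)\rfloor$ with a small constant $c_1$. If
$r<n^{2/3}$, the claim is trivial for large $C$. So let $r\ge n^{2/3}$.

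Define the polynomial $Q$ by $Q(2\cos\theta)=\sin r\theta/\sin\theta$. Then
$Q^4=\beta_0+\sum_{1\le t<4r}\beta_tP_t$ with $0\le\beta_t\le r^3$, and
$$
\int Q^4\,dG_q\le C\int_0^\pi\frac{\sin^4r\theta}{\sin^2\theta}\,d\theta\le Cr.
$$
By Theorem~\ref{th: moments},
$$
\E\Tr Q(\W)^4\le CNr+r^3\sum_{t<4r}|\E Z_t|\le Cr^4\exp(Cr^{3/2}/n).
$$
Write $2+\varepsilon=2\cosh\vartheta$, so that $\vartheta\ge c\sqrt\varepsilon$. For
$|\lambda|\ge2+\varepsilon$ we have
$$
|Q(\lambda)|\ge\sum_{j=0}^{r-1}e^{(r-1-2j)\vartheta}\ge\frac r4e^{(r-1)\vartheta/2}.
$$
Markov's inequality gives
$$
\Pb(\|\W\|\ge2+\varepsilon)\le C\exp\big(Cr^{3/2}/n-cr\sqrt\varepsilon\big).
$$
Since $r^{3/2}/n\le r\sqrt{c_1\varepsilon}$, the claim follows for small $c_1$.
\end{proof}

For later use we note that $2\cosh\vartheta\ge2+\vartheta^2$ implies
\begin{equation}\label{eq: crude}
|Z_t|\le4N\exp(tn^{-2/3}\log n)\quad\text{on }\Omega.
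\end{equation}

\section{Rate of convergence and rigidity of eigenvalues}

We now return from the coefficients $Z_t$ to $\Lambda_n$. As in \cite{GNT}, we then
take moments of order $\log n$ and smooth with a bandwidth that depends on the
distance to the edge.

\begin{proof}[Proof of Theorem~\ref{th: local}]
(i) Write $z=x+iv=\zeta+\zeta^{-1}$ with $|\zeta|<1$. Then
\begin{equation}\label{eq: v}
v\le|z-2\cos\arg\zeta|\le\frac{2(1-|\zeta|)|1-\zeta^2|}{|\zeta|}
=2(1-|\zeta|)|z^2-4|^{1/2}.
\end{equation}
Since $|z^2-4|\le(\gamma(x)+v)(4+v)$, the assumption on $v$ gives
$1-|\zeta|\ge v_0/5$. We claim that for all such $\zeta$ and all even
$p\le\log n+2$
\begin{equation}\label{eq: series}
\E^{\frac1p}\Big|\sum_{t\ge1}Z_t\zeta^{t-1}\Big|^p\one[\Omega]\le
\frac{Cp^7}{1-|\zeta|}.
\end{equation}
By \eqref{eq: crude}, the terms with $t>n^{2/3}/p$ contribute at most
$n^C\exp(-c\log^2n)\le1$. For the remaining sum we drop the indicator and expand the
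$p$-th power. Only $|\bt|\le n^{2/3}$ occurs. Put $\beta:=\max(|\zeta|,\frac12)$.
Summation by parts and Theorem~\ref{th: moments} bound the expectation by
$$
2^p\sum_{|\bt|\le n^{2/3}}\beta^{|\bt|}|\E Z_{t_1}\cdots Z_{t_p}|\le
(Cp^6)^p(1-\beta)\sum_{\tau\ge1}\tau^p\beta^\tau\le\Big(\frac{Cp^7}{1-\beta}\Big)^p.
$$
This proves \eqref{eq: series}. Part (i) follows from \eqref{eq: Taylor},
\eqref{eq: v}, \eqref{eq: series} and H\"older's inequality.

(ii) On $\Omega$ we have
$$
\mathcal L(z):=N\int\log(z-y)\,d(F_n-G_q)(y)=-\sum_{t\ge1}\frac{Z_t\zeta^t}t.
$$
Integrating \eqref{eq: series} along a radius, we get
$\E^{\frac1p}|\mathcal L(z)|^p\one[\Omega]\le Cp^7\log n$. Take $p$ close to $\log n$.
Then for each $z$ as in part (i), $|\mathcal L(z)|\le\log^9n\le CNv_0^3$ outside an
event of probability $n^{-c\log\log n}$.

Let $z_1:=x+iv$ and $z_2:=x+2iv$. For all real $y$,
$$
\Big|\one[y>x]-\frac{2\arg(z_1-y)-\arg(z_2-y)}\pi\Big|\le
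C\log\frac{|z_2-y|}{|z_1-y|}\le\frac{Cv^2}{|z_1-y|^2}.
$$
Indeed, the left side is $O(\min(1,v^3/|x-y|^3))$, and the last two expressions are
comparable. We integrate the first inequality with respect to $F_n$ and $G_q$, and use
the second one for $G_q$ only. This gives the smoothing inequality
$$
|F_n(x)-G_q(x)|\le\frac CN\big(|\mathcal L(z_1)|+|\mathcal L(z_2)|\big)
+Cv\sqrt{\gamma(x)+v}.
$$

Apply it with $v=v_0(\sqrt{\gamma(x)}+v_0)$ at all the points $x=\gamma_i$, and note
that $\gamma(\gamma_i)\asymp a_i^2$. With the required probability,
$$
\big|\#\{j:\lambda_j>\gamma_i\}-i\big|\le CNv_0(a_i+v_0)^2,\qquad0\le i\le N.
$$
The bound for $\sup|F_n-G_q|$ follows by monotonicity.

Put $l:=\lceil C_1Nv_0(a_j+v_0)^2\rceil$. Then $a_{j\pm l}\le CC_1^{1/3}(a_j+v_0)$, so
for large $C_1$ the last display implies $\gamma_{j+l}\le\lambda_j\le\gamma_{j-l}$. If
an index leaves $[0,N]$, we use the bound $|\lambda_j|\le2+v_0^2$, valid on $\Omega$,
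instead. The square root behaviour of $\rho_q$ shows that for $|i-j|\le l$
$$
|\gamma_i-\gamma_j|\le C\min\big(l/(Na_j),(l/N)^{2/3}\big)\le Cv_0(a_j+v_0).
$$
This completes the proof.
\end{proof}

\section{Fluctuations of the extreme eigenvalues}

To prove Theorem~\ref{th: TW} we compare $\W$ with a Wigner matrix. Put
$$
M:=\lfloor\mathfrak aN\rfloor,\qquad T:=M^{1/3}.
$$
For large $n$ we have $n^2\le M\le12n^2$. Let $\mathbf S$ be a symmetric $M\times M$
matrix with zero diagonal and independent uniform signs above it. By the \emph{sign
model} we mean the matrix $\W=(M-2)^{-1/2}\mathbf S$, with $Z_t$ defined by
\eqref{eq: Z} for $N=M$ and $q=M-2$. The numbers $n$, $M$ and $T$ keep their values.
By Soshnikov's theorem \cite{Sos}, in the sign model
$T^2(\lambda_j-2)_{j\le l}$ converges in distribution to $(\chi_j)_{j\le l}$ for every
fixed $l$.

Apply the Ihara--Bass identity to the complete graph. It shows that in the sign model
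$(M-2)^{t/2}\E Z_{t_1}\cdots Z_{t_k}$, where $t=|\bt|$, counts the tuples of closed
non-backtracking walks which use every edge an even number of times. Pairing the
steps along each edge, we represent such a tuple by a gluing of all the sides without
vertices of degree $1$, together with a map from its $t/2+V-L$ vertices to
$\{1,\dots,M\}$.

From now on the lengths of a trivalent gluing mean the lengths of its strips and of
the cycles formed by its closed polygons. If all lengths are at least $3$, the glued
graph is simple. Then every injective map gives a tuple of walks as above, and this
tuple determines the gluing. Hence, for $t\le cn$,
\begin{equation}\label{eq: sign}
\Big(1-\frac{Ct^2}M\Big)\sum_{\substack{\text{trivalent,}\\ \text{lengths}\,\ge3}}M^{V-L}
\le\E Z_{t_1}\cdots Z_{t_k}\le
\Big(1+\frac{Ct}M\Big)\sum_{\substack{\text{no vertex}\\ \text{of degree }1}}M^{V-L}.
\end{equation}
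Here $V\le L$, so $M^{V-L}\le n^{2(V-L)}$. By Lemma~\ref{l: sum},
Theorem~\ref{th: moments} holds for the sign model as well. The argument of
Section~\ref{sec: norm} then gives $\Pb(\Omega)\to1$ and \eqref{eq: crude} for it.

\begin{lemma}\label{l: limit}
Let $\psi_1,\dots,\psi_k$ be continuous functions on $[0,\infty)$. Let the numbers
$\psi_{jn}(t)$, $t\ge1$, vanish for $t>T\log^2n$ and satisfy
$$
\sup_t|\psi_{jn}(t)-\psi_j(t/T)|\to0,\qquad|\psi_{jn}(t)|\le C'e^{-c'(t/T)^2}
$$
for some fixed $c',C'>0$. Put $X_j^\pm:=T^{-1}\sum_t(\pm1)^t\psi_{jn}(t)Z_t$. Then
$\E X_1^+\cdots X_k^+$ converges to a finite limit $\mathcal I(\psi_1,\dots,\psi_k)$,
which is the same under $\CondI$, under $\CondH$ and in the sign model. Under $\CondH$,
for any signs $s_1,\dots,s_k$,
$$
\E X_1^{s_1}\cdots X_k^{s_k}\to
\mathcal I(\psi_j:s_j=+)\;\mathcal I(\psi_j:s_j=-),
$$
where $\mathcal I$ of the empty family is $1$.
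\end{lemma}

\begin{proof}
Expand the product into a sum over $\bt$. By Theorem~\ref{th: moments}, the terms with
$|\bt|>RT$, where $R$ is an integer, contribute at most a constant times
$$
\sum_{j\ge R}j^k\exp(Cj^{3/2}-c'j^2/k).
$$
This tends to $0$ as $R\to\infty$. Fix $R$ and restrict the sum to $|\bt|\le RT$. By
Lemma~\ref{l: sum}, the non-trivalent terms contribute $o(1)$. The trivalent terms with
$V>V_0$ contribute a quantity which tends to $0$ as $V_0\to\infty$, uniformly in $n$.

The \emph{type} $\Gamma$ of a trivalent gluing consists of the roles of the polygons,
the numbers $b_j$ of runs on the active polygons, and the skeleton. Finitely many
types have $V\le V_0$. For a fixed type the $t_j$ are linear functions of the vector
$\boldsymbol\ell$ of lengths. Count in two ways the gluings with one marked run on each
active polygon. This turns the sum over gluings into a sum over $\Gamma$ and
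$\boldsymbol\ell$ with the multiplicity
$$\mu_\Gamma(\boldsymbol\ell):=\prod_{\text{active }j}\frac{t_j}{b_j}
\prod_{\text{pairs of closed polygons}}2\ell.
$$
The degree of $\mu_\Gamma$ plus the number of lengths is $k+L$. Also $3V=2L$, so
$M^{V-L}=T^{-L}$. Therefore, if every gluing had the weight $M^{V-L}$, the contribution
of $\Gamma$ to $\E X_1^+\cdots X_k^+$ would be, up to $o(1)$, a Riemann sum of mesh
$T^{-1}$ for
\begin{equation}\label{eq: integral}
\int_{|\bt(\boldsymbol\ell)|\le R}\mu_\Gamma(\boldsymbol\ell)
\prod_{j=1}^k\psi_j(t_j(\boldsymbol\ell))\,d\boldsymbol\ell.
\end{equation}
The true weights are $O(M^{V-L})$ by \eqref{eq: weight} and \eqref{eq: exponent}. So we
may assume that all lengths exceed $\log n$. By \eqref{eq: sign}, the limit in the sign
model is \eqref{eq: integral}.

Now assume $\CondH$. For a trivalent $\pi$ we have $r=f=0$, so
$\mathsf w(w,\pi)=1+o(1)$ by Lemma~\ref{l: Wg}. We count the compatible words. At a
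vertex of degree $3$ the three labels are pairwise distinct, which leaves $(q+1)q(q-1)$
choices. The transfer matrix of reduced words is the all-ones matrix of size $q+1$ minus
a permutation matrix. It has the eigenvalue $q$ on the constant vector, and its other
eigenvalues have modulus $1$. So a strip of length $\ell$ with given end labels can be
filled in $(1+o(1))q^{\ell-1}/(q+1)$ ways, and a cycle of length $\ell$ in
$(1+o(1))q^\ell$ ways. Thus
\begin{equation}\label{eq: main weight}
\wt(\pi)=(1+o(1))\,n^{2(V-L)}\frac{[(q+1)q(q-1)]^V}{[q(q+1)]^L}
=(1+o(1))(\mathfrak an^2)^{V-L}.
\end{equation}
Since $M\sim\mathfrak an^2$, the limit is again \eqref{eq: integral}.

Under $\CondI$ the exponents alternate, so the glued graph must be bipartite. If it has
$\nu$ components, there are $2^\nu$ choices of the exponents. For each of them the
generators are counted as above. So the right side of \eqref{eq: main weight} is
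multiplied by $2^\nu\one[\text{bipartite}]$. The graph is bipartite exactly when the
parities of the lengths satisfy $L-V+\nu$ independent linear equations modulo $2$, one
for each element of a cycle basis. The average of the extra factor over the parities is
therefore $2^{V-L}$. Since now $M\sim2\mathfrak an^2$, the limit is
\eqref{eq: integral} once more.

Letting $V_0\to\infty$ and then $R\to\infty$ proves the first assertion. The limit
$\mathcal I$ is the sum over $\Gamma$ of the integrals \eqref{eq: integral} with
$R=\infty$. It converges absolutely, as we see by replacing $\psi_j$ with $|\psi_j|$.

Finally, consider the signs under $\CondH$. A strip or cycle of length $\ell$ between
the polygons $i$ and $j$ contributes $(s_is_j)^\ell$ to the product
$s_1^{t_1}\cdots s_k^{t_k}$. If $s_i\ne s_j$ for one of them, the Riemann sum alternates
and tends to $0$. Each remaining type is a disjoint union of a type on the positive
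polygons and a type on the negative ones, and its integral factorizes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th: TW}]
For $\alpha>0$ let $\nu:=2\lfloor2\alpha T^2\rfloor$ and
$Y^\pm(\alpha):=\Tr((2\pm\W)/4)^\nu\ge0$. Expanding $\cos^{2\nu}(\theta/2)$, we get
$$
Y^\pm(\alpha)=N\int\Big(\frac{2+x}4\Big)^\nu dG_q(x)
+\sum_{t\ge1}(\pm1)^t\,4^{-\nu}\binom{2\nu}{\nu+t}Z_t.
$$
By the choice of $M$, the first term tends to
$\pi^{-1}\int_0^\infty e^{-\alpha y}\sqrt y\,dy$ in all three models. The coefficients
in the sum are at most $\nu^{-1/2}e^{-t^2/(2\nu)}$ in modulus. By \eqref{eq: crude}, the
terms with $t>T\log^2n$ contribute $o(1)$ on $\Omega$. Let $\widetilde Y^\pm(\alpha)$ be
the expression without them.

By the local limit theorem, Lemma~\ref{l: limit} applies with
$\psi(t)=(4\pi\alpha)^{-1/2}e^{-t^2/(4\alpha)}$. So all mixed moments of the variables
$\widetilde Y^+(\alpha)$ converge, and the limits are the same in the three models.
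Under $\CondH$ the same holds for $\widetilde Y^-(\alpha)$, and the mixed moments of the
two families factorize in the limit.

Let $\Xi_n^\pm$ be the point process with the points $T^2(\pm\lambda_j-2)$. Then
$$
Y^\pm(\alpha)=\int\phi_\alpha\,d\Xi_n^\pm,\qquad
\phi_\alpha(y):=\Big(1+\frac y{4T^2}\Big)^\nu,
$$
and $\phi_\alpha(y)\to e^{\alpha y}$ locally uniformly. The variables $Y^\pm(\alpha)$
are tight, and hence so are the processes $\Xi_n^\pm$. Let $(\Xi^+,\Xi^-)$ be a limit in
distribution along a subsequence.

On $\Omega$ and for large $n$, every point $y$ of $\Xi_n^\pm$ with $|y|\ge R$ satisfies
$$
\phi_\alpha(y)\le e^{-\alpha R/4}\big(\phi_{\alpha/2}(y)+\phi_{2\alpha}(y)\big).
$$
So along the subsequence the variables $Y^\pm(\alpha)$ and $\widetilde Y^\pm(\alpha)$
converge jointly in distribution to $\int e^{\alpha y}\,d\Xi^\pm(y)$. The even moments
of $\widetilde Y^\pm(\alpha)$ are bounded, so their mixed moments converge to those of
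the limit.

These limits are the Laplace transforms of the moment measures of $(\Xi^+,\Xi^-)$ on
$(0,\infty)^k$, and they determine those measures. In the sign model $\Xi^+$ is the
Airy$_1$ process. Hence under $\CondI$ the moment measures of $\Xi^+$ are those of the
Airy$_1$ process. Under $\CondH$ the moment measures of $(\Xi^+,\Xi^-)$ are those of two
independent copies of it.

The Airy$_1$ process is Pfaffian with a locally bounded kernel, see
\cite[Section~3.9]{AGZ}. By Hadamard's inequality, its number of points in a bounded set
has finite exponential moments. So these moment measures determine the law, and the
limit does not depend on the subsequence. Finally,
$\Xi_n^\pm([R,\infty))\le Y^\pm(1)/\phi_1(R)$ shows that no point escapes to $+\infty$.
Therefore the $l$ largest points converge as well.
\end{proof}

\appendix

\section{Integration over the unitary group}

For a permutation $\alpha$ we denote by $|\alpha|$ the number of points minus the number
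of cycles. A \emph{monotone factorization} of a permutation $\alpha$ of an ordered set is
a representation $\alpha=(a_1\,b_1)\cdots(a_l\,b_l)$ with $a_i<b_i$ and
$b_1\le\dots\le b_l$. Its \emph{support} is the set of all $a_i$ and $b_i$.

Let $\U$ be a Haar unitary $n\times n$ matrix, and let $I$ be an ordered set with
$t\le n$ elements. For permutations $\sigma,\sigma'$ of $I$ put
$$
\delta_{\sigma,\sigma'}:=\prod_{e\in I}\one[i_e=i'_{\sigma(e)},\,j_e=j'_{\sigma'(e)}].
$$
The Weingarten formula \cite{CS}, with the expansion of S.~Matsumoto and J.~Novak
\cite{MN}, states that
\begin{equation}\label{eq: Wg}
\E\prod_{e\in I}\U_{i_ej_e}\overline{\U_{i'_ej'_e}}
=n^{-t}\sum_{\sigma,\sigma'}\delta_{\sigma,\sigma'}
\sum_{l\ge0}(-n)^{-l}H_l(\sigma^{-1}\sigma').
\end{equation}
Here $H_l(\alpha)$ is the number of monotone factorizations of $\alpha$ of length $l$. It
depends only on the conjugacy class of $\alpha$, and the series converges absolutely.

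\begin{lemma}\label{l: Wg}
If $t\le cn$, then
$$
\E\prod_{e\in I}\Big(\U_{i_ej_e}\overline{\U_{i'_ej'_e}}
-\frac1n\one[i_e=i'_e,\,j_e=j'_e]\Big)
=n^{-t}\sum_{\sigma,\sigma'}\delta_{\sigma,\sigma'}\,\mathsf w(\sigma,\sigma').
$$
If $r=|\sigma^{-1}\sigma'|$ and $f$ is the number of common fixed points of $\sigma$ and
$\sigma'$, then
$$
|\mathsf w(\sigma,\sigma')|\le2(C/n)^r(Ct/n)^f.
$$
For $r=f=0$ we have $\mathsf w(\sigma,\sigma')=1+O(t/n)$.
\end{lemma}

\begin{proof}
Put $\alpha:=\sigma^{-1}\sigma'$. Let $\omega(S,\alpha)$ be the sum of $(-n)^{-l}$ over the
monotone factorizations of $\alpha$ with support exactly $S$. It does not depend on the
set $I\supset S$.

Expand the product and apply \eqref{eq: Wg} to each subset of $I$. The term subtracted at
$e$ is exactly the factor produced by a common fixed point $e\notin S$. By inclusion and
exclusion, only those triples $(\sigma,\sigma',S)$ survive for which $S$ contains all
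common fixed points. So the identity holds with
$$
\mathsf w(\sigma,\sigma')=\sum_{S\supset S_0}\omega(S,\alpha),
$$
where $S_0$ consists of the common fixed points and the points moved by $\alpha$. Note
that $|S_0|\le2r+f$.

Fix $S$ with $s:=|S|\ge1$ and $|S\setminus S_0|=j$. Regard $\alpha$ as a permutation of
$S$. It has $\nu:=s-r$ cycles, of which $f+j$ are fixed points. Summing over all
permutations $\beta$ of $S$, we get
$$
\sum_\beta\sum_{l\ge0}H_l(\beta)(2s)^{-l}=\prod_{b=0}^{s-1}\Big(1-\frac b{2s}\Big)^{-1}
\le2^s.
$$
The conjugacy class of $\alpha$ has at least $s!/(2^s\nu!)\ge2^{-s}r!\ge(2e)^{-s}s^r$
elements. Hence
$$
H_l(\alpha)\le(4e)^s(2s)^ls^{-r}.
$$

Consider a factorization of length $l$ with support $S$. Its transpositions form a graph
on $S$ without isolated points. Let $\nu'$ be the number of its components. Each factor
merges two cycles or splits one. There are at least $s-\nu'$ merges, and $r$ more merges
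than splits. So
$$
l\ge2(s-\nu')-r=r+2(\nu-\nu').
$$
A component containing a fixed point contains at least two cycles. Therefore
$2(\nu-\nu')\ge f+j$. Summing over $l\ge r+f+j$, we obtain
$$
|\omega(S,\alpha)|\le C^sn^{-r}(s/n)^{f+j}.
$$

There are at most $t^j/j!$ sets $S$ with a given $j$. Moreover $s^j/j!\le e^s$, $s\le t$
and $s\le2r+f+j$. So these sets contribute at most $(C/n)^r(Ct/n)^{f+j}$, and it remains
to sum over $j$. For $r=f=0$ the empty set contributes $1$.
\end{proof}

\section{Auxiliary lemmas}

Both lemmas below are standard facts on maps. We include the short proofs. Let
$\kappa,\epsilon,\pi$ be matchings of a set with $2K$ elements, and recall the definition
\eqref{eq: defect}.

\begin{lemma}\label{l: Euler}
The defect is additive over the orbits of $(\kappa,\epsilon,\pi)$, and each orbit has
nonnegative defect. An orbit containing $F$ orbits of $(\kappa,\epsilon)$ has defect at
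least $F$, unless $F=1$ and its defect is $0$.
\end{lemma}

\begin{proof}
Additivity is clear, so assume that there is a single orbit. Take one triangle for each
element, with sides named $\kappa,\epsilon,\pi$, and glue the sides according to the
matchings. This gives a closed connected surface with $2K$ faces, $3K$ edges and
$F+\#(\pi,\kappa)+\#(\pi,\epsilon)$ vertices. Its Euler characteristic is $2F-g$, and it
is at most $2$. Hence $g\ge2F-2$, which implies both claims.
\end{proof}

\begin{lemma}\label{l: count}
For given $\kappa$, $\epsilon$ and $g$, at most $C^Kg!$ matchings $\pi$ satisfy
$g(\kappa,\epsilon,\pi)=g$.
\end{lemma}

\begin{proof}
Let $K\ge1$ and $F:=\#(\kappa,\epsilon)$. Fix the values $a=\#(\pi,\kappa)$ and
$b=\#(\pi,\epsilon)$. For a given $\pi$, the sum of $X^{\#(\pi,\tilde\kappa)}$ over all
matchings $\tilde\kappa$ is $X(X+2)\cdots(X+2K-2)$. The coefficient of $X^a$ is at most
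$2^K(2K)^{K-a}$. So there are at most $C^KK^{3K-a-b}$ triples
$(\tilde\kappa,\tilde\epsilon,\pi)$ with the values $a$ and $b$.

On the other hand, at most $2^KF!$ permutations commute with both $\kappa$ and $\epsilon$.
So the pair $(\kappa,\epsilon)$ has at least $(2K)!/(2^KF!)\ge c^KK^{2K-F}$ conjugates, and
all of them admit the same number of matchings $\pi$. This number is therefore at most
$$
C^KK^{K+F-a-b}=C^KK^g\le C^Ke^Kg!.
$$
We finish by summing over the at most $K$ possible pairs $(a,b)$.
\end{proof}

\end{document}
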